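\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\def\R{{\mathbb R}}
\def\e{{\varepsilon}}
\def\CC{{\mathcal C}}
\def\MM{{\mathcal M}}
\def\PP{{\mathcal P}}
\def\GG{{\mathcal G}}
\def\TT{{\mathcal T}}
\def\DD{{\mathcal D}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\sgn{\operatorname{sgn}}

\begin{document}

\title[Fractional NLS without localization]{Almost global solutions of fractional Schr\"odinger equations in one dimension without localization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the cubic equation
\[
i\partial_tu-\Lambda u=c_0|u|^2u,\qquad \Lambda=|\partial_x|^\alpha,\quad 0<\alpha<1,
\]
on the line. For $\alpha=1/2$ it is a model for two-dimensional gravity water waves. We prove that data of size $\e$ in $H^s$, $s>1/2$, with no assumption of spatial decay, lead to solutions that stay of size $\e$ for times $\exp(c\log^2(1/\e))$. On this time scale the distribution of mass in frequency is almost constant. Both signs of $c_0$ are allowed, including the sign of the water wave problem, for which envelope solitons obstruct dispersive decay. For such focusing problems the time scale conjectured by Ifrim and Tataru is $\e^{-8}$.
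\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper is about the long-time behavior of small solutions $u:\R_t\times\R_x\to\mathbb C$ of
\begin{equation}\label{model}
i\partial_tu-\Lambda u=c_0|u|^2u,\qquad u(0)=u_0,\qquad \Lambda=|\partial_x|^\alpha,
\end{equation}
where $\alpha\in(0,1)$ and $c_0\in\R$. For $\alpha=1/2$ this is the gauge-invariant case of the water wave model studied by Ionescu and Pusateri \cite{IP1}. It also belongs to the Majda--McLaughlin--Tabak family \cite{MMT}.

The global theory of \cite{IP1} is for localized data, which disperse at the rate $t^{-1/2}$. We assume only that a Sobolev norm is small. Our main result is the following:

\begin{theo}\label{main}
Let $\alpha\in(0,1)$, $c_0\in\R$, and $s>1/2$. There are constants $\overline\e,c,C>0$ such that if
\[
\|u_0\|_{H^s}\le\e\le\overline\e,\qquad T_\e:=\exp\big(c\log^2(1/\e)\big),
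\]
then \eqref{model} has a unique solution $u\in C([-T_\e,T_\e]:H^s)$, and
\begin{equation}\label{concl1}
\sup_{|t|\le T_\e}\|u(t)\|_{H^s}\le 2\e.
\end{equation}
In addition, for any $\phi\in C^2(\R)$ with $|\phi^{(l)}(\xi)|\le\langle\xi\rangle^{2s-l}$ for $l=0,1,2$,
\begin{equation}\label{concl2}
\sup_{|t|\le T_\e}\Big|\int_\R\phi(\xi)\big(|\widehat u(t,\xi)|^2-|\widehat{u_0}(\xi)|^2\big)\,d\xi\Big|\le C\e^{2+1/20}.
\end{equation}
\end{theo}

{\bf Remark:} The time $T_\e$ exceeds every power of $1/\e$, at one fixed regularity. The conservation laws alone do not give this. The critical space is $\dot H^{(1-\alpha)/2}$ and the energy controls only $H^{\alpha/2}$, so the equation is energy-critical for $\alpha=1/2$ and supercritical for $\alpha<1/2$. We do not prove global existence, and we do not treat the full water wave system.

\subsection{Previous results on non-localized data}
For small localized data, global existence and modified scattering for \eqref{model} were proved in \cite{IP1} for $\alpha=1/2$, and by Zhang and Zhao \cite{ZZ} for $1/3<\alpha<1$. Without localization, the energy inequality gives the lifespan $\e^{-2}$, and the $L^4_tL^\infty_x$ Strichartz estimate gives $\e^{-4}$. When $\alpha>2/3$ that estimate also gives a local theory in the energy space. This yields global existence of small solutions, but no uniform bound in $H^s$.

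Ifrim and Tataru \cite{IT1,IT2,ITc} formulated two conjectures for one-dimensional cubic flows with non-localized data of size $\e$. In the defocusing case the solutions should be global and dispersive. They proved this for Schr\"odinger dispersion in \cite{IT1}, and for a large class of smooth dispersion relations in \cite{IT4}. In the focusing case the solutions should stay of size $\e$ for times $\e^{-8}$. They proved this for Schr\"odinger dispersion in \cite{IT2}, which is the work closest to ours. They also conjectured there that $\e^{-8}$ is sharp for generic focusing flows, which need not be Hamiltonian. For quasilinear Klein--Gordon equations on the line, Huang, Ifrim, and Tataru \cite{HIT} reach $\e^{-4}$.

Theorem \ref{main} gives the conjectured $\e^{-8}$ bound for \eqref{model}. It also shows that for this Hamiltonian flow no power of $\e$ is a barrier.

\subsection{Motivation: envelope solitons in deep water}
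For two-dimensional gravity water waves with small localized data, almost global existence is due to Wu \cite{Wu}. Global existence is due to Ionescu--Pusateri \cite{IP2} and Alazard--Delort \cite{AD}; see also \cite{IT0}. For non-localized data, global existence was obtained recently in three dimensions by Ifrim, Pineau, and Tataru \cite{IPT}. In two dimensions Zheng \cite{Zh} proved the lifespan $\e^{-4}$; see also \cite{DIP}.

The main obstacle in two dimensions is that modulations of a wave train obey the focusing cubic NLS \cite{Za}. Since $\Lambda''<0$, the model \eqref{model} has the same feature when $c_0>0$. Arbitrarily small data can then contain envelope solitons and their bound states, at many frequencies at once. The self-interaction of such an object is not integrable in time, so a bound that accumulates it can only reach a fixed power of $1/\e$.

These objects are not expected to last forever. Formal and numerical studies \cite{RNZ,PZ} indicate that they emit weak counter-propagating waves and drift to higher frequencies. This suggests that \eqref{concl2} fails eventually, although we do not prove it.

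\vskip8pt
We now describe the proof. From \cite{IT1,IT2,IT4} we take the use of frequency-localized balance laws, together with interaction Morawetz functionals (which go back to \cite{CKSTT,PV}) and frequency envelopes \cite{Tao}. What is new is that the solution itself chooses the frequency cutoffs. Let
\[
U(t,a):=\int_\R(\xi-a)_+|\widehat u(t,\xi)|^2\,d\xi.
\]
Mass and momentum are conserved, so $U(t,a)$ changes only through interactions that straddle the frequency $a$. We replace $U$ by a concave envelope, in the manner of \cite{LL}. The envelope involves only cuts $a$ near which the mass has small density on all scales, and these stay away from the solitons. The cuts may jump in time, but this costs nothing, since the derivative of a maximum can be computed at a maximizer.

Interactions across such a cut are transversal. We pay for them with an interaction potential, as in Glimm's method \cite{Gl}. This potential needs cuts of its own, which we obtain from a joint maximization. The new cuts are worse by a constant factor, while the error improves by a power of $\e$. The construction can be repeated $c\log(1/\e)$ times, and this gives $T_\e$.

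In section \ref{s2} we reduce Theorem \ref{main} to a bootstrap estimate, Proposition \ref{boot}. In section \ref{s3} we derive this proposition from four lemmas. The iteration is carried out in section \ref{s4}, and the two variational lemmas are proved in section \ref{s5}. Section \ref{s6} contains the multilinear analysis.

\section{Proof of Theorem \ref{main}}\label{s2}

We use the unitary Fourier transform, and we write $D=-i\partial_x$, $\Lambda(\xi)=|\xi|^\alpha$, and
\[
d\mu_t:=|\widehat u(t,\xi)|^2\,d\xi.
\]
The letter $\lambda$ always denotes an element of $2^{\mathbb Z}$. Constants may depend on $\alpha,s,c_0$, and $\e$ is small in terms of all of them. The local theory follows from the contraction principle, since $H^s$ is an algebra.

\begin{pro}\label{local}
For $u_0\in H^s$ there are $T_0=T_0(\|u_0\|_{H^s})>0$ and a unique solution $u\in C([-T_0,T_0]:H^s)$ of \eqref{model}. It depends continuously on $u_0$, conserves the $L^2$ norm, and preserves any higher Sobolev regularity of $u_0$.
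\end{pro}

We fix the parameters
\begin{equation}\label{par}
A_0:=4000,\quad A:=10^7A_0,\quad K:=\e^{-1/10},\quad N:=\lfloor\log K/\log A\rfloor,\quad T:=K^{N/4}.
\end{equation}
Thus $\log T\approx\log^2(1/\e)$ and $\log T\le K^{1/10}$. We define a frequency envelope by
\[
M_\lambda:=\lambda^{-2s}\Big[\frac{\e^2}{\lambda}+\sum_{\lambda'\ge1}\min\Big(\frac\lambda{\lambda'},\frac{\lambda'}\lambda\Big)\lambda'^{2s}\,\mu_0\big(\lambda'/2\le|\xi|\le4\lambda'\big)\Big]\qquad\text{if }\lambda\ge1,
\]
and $M_\lambda:=M_1$ if $\lambda<1$. Let $\omega(\lambda):=\lambda^{1-\alpha}+\lambda$. Since $s>1/2$, we have
\begin{equation}\label{env}
\begin{gathered}
\mu_0(\lambda/2\le|\xi|\le4\lambda)\le M_\lambda,\qquad M_{2\lambda}\le M_\lambda\lesssim M_{2\lambda},\\
\sum_{\lambda\ge1}\lambda^{2s}M_\lambda\lesssim\e^2,\qquad \sum_\lambda\big(\omega(\lambda)M_\lambda\big)^{1/2}\lesssim\e.
\end{gathered}
\end{equation}
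The theorem rests on the following estimate.

\begin{pro}\label{boot}
Let $T_1\le T$, and let $u\in C([0,T_1]:H^\infty)$ be a solution of \eqref{model} such that
\begin{equation}\label{ba}
\mu_t(\lambda\le|\xi|\le2\lambda)\le2M_\lambda\qquad\text{for all }\lambda\text{ and }t\in[0,T_1].
\end{equation}
If $\phi\in C^2$ is supported in $\{\lambda/2\le|\xi|\le4\lambda\}$ and $|\phi''|\le\lambda^{-2}$, then
\begin{equation}\label{bc}
\sup_{t\in[0,T_1]}\Big|\int\phi\,d\mu_t-\int\phi\,d\mu_0\Big|\lesssim K^{-1/2}M_\lambda.
\end{equation}
\end{pro}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{local} and time reversal, it suffices to prove the bounds for $u_0\in H^\infty$ and $0\le t\le T$. The function
\[
t\mapsto\sup_\lambda M_\lambda^{-1}\mu_t(\lambda\le|\xi|\le2\lambda)
\]
is continuous, because $M_\lambda\gtrsim\e^2\langle\lambda\rangle^{-2s-1}$. It is at most $1$ at $t=0$. As long as it is at most $2$, the estimate \eqref{bc}, applied to a cutoff of $\{\lambda\le|\xi|\le2\lambda\}$, shows that it is at most $3/2$. By \eqref{env} and conservation of mass, \eqref{ba} controls the $H^s$ norm. Hence the solution extends to $[0,T]$ and satisfies \eqref{ba} there.

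To prove \eqref{concl2} we may subtract $\phi(0)$ from $\phi$, again by conservation of mass. We then decompose dyadically and apply \eqref{bc}. The total error is at most
\[
CK^{-1/2}\Big(\sum_{\lambda<1}\lambda M_\lambda+\sum_{\lambda\ge1}\lambda^{2s}M_\lambda\Big)\lesssim\e^{2+1/20}.
\]
The bound \eqref{concl1} follows by taking $\phi$ to be a multiple of $\langle\xi\rangle^{2s}$.
\end{proof}

\section{Proof of Proposition \ref{boot}}\label{s3}

From now on $u$ is as in Proposition \ref{boot}, and we often omit the variable $t$.

\subsection{Notation}
Let $I(b,r):=[b-r,b+r]$. A \emph{bump} adapted to an interval $I$ is a function supported in $I$ whose derivative of order $l$ is $O_l(|I|^{-l})$. We use the same word for products of intervals.

Fix an even function $k$ such that
\[
\operatorname{supp}\widehat k\subset[-1,1],\qquad \int k=1,\qquad k\approx\langle x\rangle^{-3/2},\qquad |k'|\lesssim k.
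\]
For example, convolve $\langle x\rangle^{-3/2}$ with a nonnegative band-limited Schwartz function. With $k_r(x):=rk(rx)$ and $r'\le r$ we have
\begin{equation}\label{ker}
k_r*k_{r'}\lesssim k_{r'},\qquad k_r\lesssim(r/r')k_{r'},\qquad k_{r'}\lesssim(r/r')^{1/2}k_r.
\end{equation}
Fix a smooth $\varphi:\R\to[0,1]$ supported in $[-1,1]$ and equal to $1$ on $[-1/2,1/2]$. Let
\[
\varphi_{b,r}(\xi):=\varphi((\xi-b)/r),\qquad u_{b,r}:=\varphi_{b,r}(D)u,\qquad n_{b,r}:=k_{r/K}*|u_{b,r}|^2.
\]
Then
\begin{equation}\label{bern}
\|n_{b,r}\|_{L^1}\le\mu_t(I(b,r)),\qquad \|n_{b,r}\|_{L^\infty}\lesssim r\mu_t(I(b,r)).
\end{equation}
If $p$ is a bump adapted to a subinterval of $I(b,r/2)$ of length $\approx r$, then $p(D)u=p(D)u_{b,r}$. Therefore
\begin{equation}\label{dom}
k_{r/K}*|p(D)u|^2\lesssim n_{b,r},\qquad k_r*|p(D)u|^2\lesssim Kn_{b,r}.
\end{equation}

A \emph{pair} $(\xi,\eta)$ consists of two distinct nonzero frequencies. To a pair we attach the quantities
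\begin{gather*}
r:=\frac{\min(|\xi-\eta|,|\xi|)}{100},\qquad r':=\frac{\min(|\xi-\eta|,|\eta|)}{100},\qquad \Delta:=|\Lambda'(\xi)-\Lambda'(\eta)|,\\
B(t,\xi,\eta):=\int n_{\xi,r}\,n_{\eta,r'}\,dx,\qquad \widetilde B(t,\xi,\eta):=\int n_{\xi,8r}\,n_{\eta,8r'}\,dx.
\end{gather*}
The radii change by at most a factor $2$ on $I(\xi,9r)\times I(\eta,9r')$. Splitting $\varphi_{\xi,8r}$ and $\varphi_{\eta,8r'}$ into small bumps and using \eqref{dom}, we get
\begin{equation}\label{avg}
\widetilde B(\xi,\eta)\lesssim\frac1{rr'}\iint_{I(\xi,9r)\times I(\eta,9r')}B.
\end{equation}
Write $M_\xi:=M_\lambda$ if $\lambda\le|\xi|<2\lambda$. We measure the interactions of well separated frequencies by
\[
X(\delta):=\sup_{|\xi-\eta|\ge\delta\max(|\xi|,|\eta|)}\frac{\int_0^{T_1}B(t,\xi,\eta)\,dt}{M_\xi M_\eta\,\omega(\min(|\xi|,|\eta|))},\qquad X_*:=X\Big(\frac1{10K}\Big).
\]
By \eqref{ba} and \eqref{bern}, $X(\delta)\lesssim T$ for every $\delta$.

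Fix an even smooth $\chi:\R\to[0,1]$ supported in $I(0,2\cdot10^4)$ and equal to $1$ on $I(0,10^4)$. For $\lambda/5\le|a|\le5\lambda$, we measure the interactions of nearby frequencies around $a$ by
\begin{equation}\label{F}
F_\lambda(t,a):=C_1K^2\int_{\lambda/T\le|g|\le\lambda/K}\int_\R\chi\Big(\frac{a-\xi}{|g|}\Big)B(t,\xi,\xi+g)\,\frac{d\xi\,dg}{|g|}.
\end{equation}

Let $\mu^\lambda_t$ be the restriction of $\mu_t$ to $\{\lambda/8\le|\xi|\le8\lambda\}$. Given $\lambda$ and $t$, we say that a frequency $b$ is \emph{$(\theta,r)$-good} if
\[
\mu_t^\lambda(I(b,h))\le\theta h\qquad\text{for all }h\ge r.
\]
We say that $b$ is \emph{$\theta$-good} if it is $(\theta,\lambda/T)$-good. This means that $\MM(b)\le\theta$, where
\[
\MM(b):=\sup_{h\ge\lambda/T}h^{-1}\mu^\lambda_t(I(b,h)).
\]

A function $\CC(t,a)$ is \emph{admissible} if it is $C^2$ in $a$, it is Lipschitz in $t$ uniformly in $a$, and for almost every $t$ the derivative $\partial_t\CC(t,a)$ exists for all $a$. Finally, $\PP(b,r)$ is the set of probability measures on $I(b,r)$ with barycenter $b$, and
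\[
U(t,a):=\int(\xi-a)_+\,d\mu_t(\xi),\qquad \Box_hf(a):=f(a+h)-2f(a)+f(a-h).
\]

\subsection{The main lemmas}
The first lemma is a balance law in which the source is charged only to the points where the weight fails to be affine.

\begin{lem}\label{flux}
If the constant $C_1$ in \eqref{F} is large enough, then there are functions $E_\lambda(t)\ge\e^2\lambda M_\lambda/T$ with
\begin{equation}\label{E}
\int_0^{T_1}E_\lambda\,dt\lesssim K^3\e^2(1+X_*)\lambda M_\lambda
\end{equation}
for which the following statements hold.

(i) If $\lambda/4\le|a|\le4\lambda$ and $|a-\xi|\le2|\xi-\eta|\le2\lambda/K$, then $K^2|\xi-\eta|\,\widetilde B(\xi,\eta)\lesssim F_\lambda(a)+E_\lambda$.

(ii) Let $\lambda/4\le|b|\le4\lambda$ and $0<r\le|b|/100$. Let $\psi$ be a real continuous function supported in $I(b,3r)$ such that $\psi''$ is a finite measure. Then $n:=k_{r/K}*\Re(\overline u\,\psi(D)u)$ satisfies an identity $\partial_tn+\partial_xj=q$ with $j\in L^1\cap L^\infty$ and
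\begin{equation}\label{src}
\Big|\frac d{dt}\int\psi\,d\mu_t\Big|\le\|q\|_{L^1}\le\int\big(F_\lambda(a)+E_\lambda\big)\,d|\psi''|(a).
\end{equation}

(iii) Assume also that $\psi\ge\frac12\varphi_{b,r}^2$, $\|\psi''\|\le2/r$, and $\mu_t(I(b,8r))\lesssim K^{-1}r\lambda^{\alpha-2}$. Let $\widetilde n:=n_{b,8r}$, and let $V_-$ and $V_+$ be the minimum and the maximum of $\Lambda'$ on $I(b,3r)$. Then each of the functions
\[
n-\tfrac12n_{b,r},\qquad \frac{j-V_-n}{V_+-V_-},\qquad \frac{V_+n-j}{V_+-V_-}
\]
lies between $-CK^{-3/4}\widetilde n$ and $C\widetilde n$.
\end{lem}

The second lemma says that concave envelopes select good cuts.

\begin{lem}\label{select}
Fix $t$. Let $I(b,r)\subset\{\lambda/4\le|a|\le4\lambda\}$, and assume that $b$ is $(\theta,r)$-good. Let $f$ be a continuous function on $I(b,r)$ that differs from an affine function by at most $2\theta r^2$. Assume that
\[
|\Box_hf(a)|\le h^2\big(\theta+\MM(a)/8\big)\qquad\text{whenever }h\ge\lambda/T\text{ and }I(a,h)\subset I(b,r).
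\]
Then every maximizer $\nu\in\PP(b,r)$ of $\int[U(a)+f(a)-200\,\theta(a-b)^2]\,d\nu(a)$ is supported on $A_0\theta$-good points.
\end{lem}

The third lemma is an interaction Morawetz inequality with such cuts. Primed objects refer to the second frequency of the pair.

\begin{lem}\label{mor}
Let $(\xi,\eta)$ be a pair and let $\Gamma\ge K$. Assume that
\[
I(\xi,3r)\subset\{\lambda/4\le|a|\le4\lambda\},\qquad 0<\theta\lambda^{2-\alpha}\le K^{-1},
\]
and that $\CC$ is admissible on $I(\xi,3r)$ with $|\partial_a^2\CC|\le\theta$. Assume the same for $\eta,r',\lambda',\theta',\CC'$. Then there is a function $R(t)=O(\Gamma)$ such that
\begin{equation}\label{H}
H(t):=\frac{2\Gamma}{\theta r^2}\sum_{l=-1}^1\CC(t,\xi+2lr)+\frac{2\Gamma}{\theta'r'^2}\sum_{l=-1}^1\CC'(t,\eta+2lr')+R(t)
\end{equation}
has the following property. For almost every $t$ at which all points of $I(\xi,2r)$ are $(\theta,r)$-good and all points of $I(\eta,2r')$ are $(\theta',r')$-good,
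\begin{equation}\label{dH}
\begin{split}
\dot H\le{}&\frac{\Delta}{\theta r\,\theta'r'}\big(-cB+CK^{-3/4}\widetilde B\big)\\
&+\frac\Gamma{\theta r^2}\int(\partial_t\CC+2F_\lambda+2E_\lambda)\,d\pi+\frac\Gamma{\theta'r'^2}\int(\partial_t\CC'+2F_{\lambda'}+2E_{\lambda'})\,d\pi'.
\end{split}
\end{equation}
Here $\pi$ and $\pi'$ are positive measures of mass $6$. They are supported on the $A_0\theta$-good points of $I(\xi,3r)$ and the $A_0\theta'$-good points of $I(\eta,3r')$, respectively.

When the other data are fixed, $R$ is continuous in $(t,\xi,\eta)$ and Lipschitz in $t$, locally uniformly in $(\xi,\eta)$. The exceptional set of triples $(t,\xi,\eta)$ has measure zero.
\end{lem}

By \eqref{ba} we can fix a constant $C_2$ such that, with
\[
\theta_\lambda:=C_2K^2M_\lambda/\lambda,
\]
every frequency is $(\theta_\lambda,r)$-good at all times when $r\ge\lambda/(100K^2)$. The last lemma provides a small corrector whose decrease pays for $F_\lambda$ at good cuts.

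\begin{lem}\label{corr}
For each $\lambda$ there is an admissible function $\CC_\lambda$ on $\{\lambda/2\le|a|\le3\lambda\}$ such that
\[
|\partial_a^2\CC_\lambda|\le\theta_\lambda,\qquad |\CC_\lambda|\lesssim K^{-1/2}\lambda M_\lambda.
\]
For almost every $t$, at every $A_0\theta_\lambda$-good point $a$, it satisfies
\begin{equation}\label{dC}
\partial_t\CC_\lambda(t,a)\le-3F_\lambda(t,a)+E_\lambda(t).
\end{equation}
\end{lem}

We will also use the following elementary fact. Suppose $\GG(t)=\max_\nu g(t,\nu)$, the maximum at an interior time $t_0$ is attained at $\nu_0$, and both $\GG$ and $g(\cdot,\nu_0)$ are differentiable at $t_0$. Then
\begin{equation}\label{envthm}
\dot\GG(t_0)=\partial_tg(t_0,\nu_0),
\end{equation}
because $\GG-g(\cdot,\nu_0)$ has a minimum at $t_0$.

\subsection{Conclusion of the proof}
{\bf Step 1.} We show first that
\begin{equation}\label{Efinal}
\int_0^{T_1}E_\lambda\,dt\lesssim K^{-8}\lambda M_\lambda.
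\end{equation}
Let $K^{-2}\le\delta\le1$ and $|\xi-\eta|\ge\delta\max(|\xi|,|\eta|)$. Choose $\lambda,\lambda'$ with $\lambda\le|\xi|<2\lambda$ and $\lambda'\le|\eta|<2\lambda'$. We apply Lemma \ref{mor} with
\[
\Gamma=K,\qquad (\theta,\CC)=(\theta_\lambda,\CC_\lambda),\qquad (\theta',\CC')=(\theta_{\lambda'},\CC_{\lambda'}).
\]
This is allowed because $\theta_\lambda\lambda^{2-\alpha}\lesssim K^2\e^2$, and the goodness condition holds at all times. We have
\[
\theta r^2\gtrsim K^{-2}\lambda M_\lambda,\qquad \theta r\lesssim K^2M_\lambda,\qquad \Delta\gtrsim K^{-2}\min(|\xi|,|\eta|)^{\alpha-1},
\]
and similarly for the primed quantities. In particular $|H|\lesssim K^3$. By \eqref{dC}, the two integrands in \eqref{dH} are at most $3E_\lambda$ and $3E_{\lambda'}$. We integrate \eqref{dH} in time, and use \eqref{avg} and \eqref{E}. The result is
\[
X(\delta)\le CK^{-3/4}X(\delta/2)+CK^9+CK^{12}\e^2X_*.
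\]
We iterate this $N$ times, starting from $\delta=1/(10K)$, which is possible since $2^N\le K/10$. As $X\lesssim T$ and $(CK^{-3/4})^NT\le1$, we obtain $X_*\lesssim K^9+K^{12}\e^2X_*$. Since $K^{12}\e^2=K^{-8}$, it follows that $X_*\lesssim K^9$. Now \eqref{E} gives \eqref{Efinal}.

{\bf Step 2.} We prove \eqref{bc}. After a partition of unity and a bounded change of $\lambda$, we may assume that $\phi$ is real and supported in $I(b,|b|/100)$, with $\lambda\le|b|\le2\lambda$. Let $r:=\lambda/K$, and let $\phi_1$ be the piecewise linear interpolant of $\phi$ on $r\mathbb Z$. Then $|\phi-\phi_1|\lesssim K^{-2}$, and
\[
\phi_1=\sum_i\gamma_i(\,\cdot-b_i)_+,\qquad \sum_i|\gamma_i|\lesssim\lambda^{-1},\qquad \sum_i\gamma_i=\sum_i\gamma_ib_i=0.
\]
We define
\[
Y(t):=\sum_i\gamma_i\max_{\nu\in\PP(b_i,r)}\int\big[U+(\sgn\gamma_i)\,\CC_\lambda-200\,\theta_\lambda(a-b_i)^2\big]\,d\nu(a).
\]
The $i$-th maximum differs from $U(b_i)$ by at most $\sup|\CC_\lambda|+r\mu_t(I(b_i,r))$. Hence
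\begin{equation}\label{Y}
\Big|Y(t)-\int\phi\,d\mu_t\Big|\lesssim K^{-1/2}M_\lambda.
\end{equation}

Let $\nu_i$ be maximizers at time $t$. By Lemma \ref{select} they are supported on $A_0\theta_\lambda$-good points. The function $\psi:=\sum_i\gamma_i\int(\,\cdot-a)_+\,d\nu_i(a)$ is supported in $I(b,3|b|/100)$, and $\psi''=\sum_i\gamma_i\nu_i$. By \eqref{envthm}, \eqref{src}, and \eqref{dC}, for almost every $t$,
\[
\dot Y\le\sum_i|\gamma_i|\int(F_\lambda+E_\lambda+\partial_t\CC_\lambda)\,d\nu_i\lesssim\lambda^{-1}E_\lambda.
\]
Together with \eqref{Efinal} and \eqref{Y}, this bounds $\int\phi\,d\mu_t-\int\phi\,d\mu_0$ from above as required. The same argument applies to $-\phi$. \qed

\section{Proof of Lemma \ref{corr}}\label{s4}

We fix $\lambda$ and write $F=F_\lambda$ and $E=E_\lambda$. For $0\le\ell\le N$ let
\[
\theta^\ell:=A^\ell A_0\theta_\lambda,\qquad \DD_\ell:=\big\{(\tfrac12-\ell K^{-1/2})\lambda\le|a|\le(3+\ell K^{-1/2})\lambda\big\}.
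\]
By downward induction we construct admissible functions $\CC^\ell$ on $\DD_\ell$, and functions $e_\ell(t)\ge0$, such that
\begin{equation}\label{ind1}
|\partial_a^2\CC^\ell|\le K^{-1/2}\theta^\ell,\qquad |\CC^\ell|\le K^{-1/2}\theta^\ell(\lambda/K)^2,
\end{equation}
and, for almost every $t$ and every $\theta^\ell$-good point $a\in\DD_\ell$,
\begin{equation}\label{ind2}
\partial_t\CC^\ell(t,a)\le-3F(t,a)+e_\ell(t).
\end{equation}
By \eqref{bern} we have $F\lesssim\lambda^2M_\lambda^2\lesssim\e^2\lambda M_\lambda$. We can therefore start with $\CC^N=0$ and $e_N=C\e^2\lambda M_\lambda$.

{\bf Step 1.} Assume that $\CC^{\ell+1}$ has been constructed. Let
\[
\vartheta:=10^7\theta^\ell,\qquad \beta:=\vartheta\lambda^{2-\alpha},\qquad \Gamma:=K^{-8/3}\beta^{-1}.
\]
Since $A^N\le K$, we have $\beta\lesssim K^3\e^2$. Thus $\beta\le K^{-4}$ and $\Gamma\ge K$.

Let $a\in\DD_\ell$, and consider a pair $(\xi,\eta)=(\xi,\xi+g)$ that occurs in \eqref{F}. Then $r=r'=|g|/100$ and $\Delta\approx|g|\lambda^{\alpha-2}$. The intervals $I(\xi,3r)$ and $I(\eta,3r)$ lie in $\DD_{\ell+1}$. Let $H_{\xi,g}$ be the function given by Lemma \ref{mor}, with $\theta=\theta'=\vartheta$ and $\CC=\CC'=\CC^{\ell+1}$. For a large constant $C_3$ we define
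\begin{equation}\label{Cl}
\CC^\ell(t,a):=C_3K^2\beta\vartheta\int_{\lambda/T\le|g|\le\lambda/K}\int_\R\chi\Big(\frac{a-\xi}{|g|}\Big)H_{\xi,g}(t)\,d\xi\,dg.
\end{equation}
This function is admissible, by Fubini's theorem and dominated convergence.

We insert \eqref{H} into \eqref{Cl}. In the term containing $R$ we let the derivatives in $a$ fall on $\chi$. The other terms are convolutions in $a$ with translates of $\CC^{\ell+1}$, and there we let them fall on $\CC^{\ell+1}$. Since $K^2\beta\Gamma=K^{-2/3}$ and $\int dg/|g|\lesssim\log T$, we get
\begin{align*}
|\partial_a^2\CC^\ell|&\lesssim K^{-2/3}\log T\,\big(\vartheta+\sup|\partial_a^2\CC^{\ell+1}|\big),\\
|\CC^\ell|&\lesssim K^{-2/3}\log T\,\big(\vartheta(\lambda/K)^2+\sup|\CC^{\ell+1}|\big).
\end{align*}
As $\log T\le K^{1/10}$, these bounds imply \eqref{ind1}.

{\bf Step 2.} Assume that $a$ is $\theta^\ell$-good at time $t$. If $b\in I(\xi,2r)\cup I(\eta,2r)$ and $h\ge r$, then
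\[
I(b,h)\subset I(a,h+3\cdot10^4|g|).
\]
The radius on the right lies between $\lambda/T$ and $10^7h$. So $b$ is $(\vartheta,r)$-good, and \eqref{dH} applies. The measures $\pi$ and $\pi'$ are supported on $\theta^{\ell+1}$-good points, since $A_0\vartheta=\theta^{\ell+1}$.

Now $\Delta/(\vartheta r)^2\approx(\beta\vartheta|g|)^{-1}$. By Lemma \ref{flux} (i), at every point of the support of $\pi$,
\[
\frac{CK^{-3/4}\Delta}{(\vartheta r)^2}\,\widetilde B\lesssim\frac{K^{-11/4}}{\beta\vartheta g^2}(F+E)\ll\frac\Gamma{\vartheta r^2}(F+E).
\]
Therefore, by \eqref{dH} and the induction hypothesis \eqref{ind2},
\begin{align*}
\dot H_{\xi,g}&\le-\frac{cB}{\beta\vartheta|g|}+\frac\Gamma{\vartheta r^2}\int\big(\partial_t\CC^{\ell+1}+3F+3E\big)\,d(\pi+\pi')\\
&\le-\frac{cB}{\beta\vartheta|g|}+\frac{12\Gamma}{\vartheta r^2}(e_{\ell+1}+3E).
\end{align*}
We insert this into \eqref{Cl} and choose $C_3$ so that $cC_3\ge3C_1$. It follows that
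\[
\partial_t\CC^\ell(t,a)\le-3F(t,a)+CK^{-2/3}\log T\,(e_{\ell+1}+3E).
\]
Thus \eqref{ind2} holds with $e_\ell:=K^{-1/2}(e_{\ell+1}+E)$, and the induction is complete.

Finally, $K^{-N/2}=T^{-2}$ and $E\ge\e^2\lambda M_\lambda/T$. Hence
\[
e_0\le K^{-N/2}e_N+2K^{-1/2}E\le E.
\]
The function $\CC_\lambda:=\CC^0$ has all the required properties. \qed

\section{Proofs of Lemmas \ref{select} and \ref{mor}}\label{s5}

\subsection{Proof of Lemma \ref{select}}
On $I(b,r)$ the function $U$ differs from an affine function by at most $r\mu_t(I(b,r))\le\theta r^2$. Subtracting an affine function does not change the maximizers. So $\nu$ maximizes $\int\Phi\,d\nu$, where
\[
\Phi(a)=f_1(a)-200\,\theta(a-b)^2,\qquad |f_1|\le3\theta r^2,
\]
and $f_1-U-f$ is affine. The maximum is the value at $b$ of the concave envelope of $\Phi$. Let $L$ be a supporting line of the envelope at $b$. Then $L\ge\Phi$ and $L(b)=\int\Phi\,d\nu\le3\theta r^2$, and so $L=\Phi$ on the support of $\nu$.

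Let $a=b+y$ belong to this support. From $2\Phi(b+y/2)\le L(b)+\Phi(a)$ we get $100y^2\le12r^2$. Thus $|a-b|\le r/2$, and $\Box_h\Phi(a)\le0$ for $h\le r/2$. Moreover,
\[
\Box_hU(a)=\int(h-|\xi-a|)_+\,d\mu_t\ge\frac h2\,\mu_t(I(a,h/2)).
\]
Taking $h=2\rho$, we find
\[
\rho^{-1}\mu_t(I(a,\rho))\le1604\,\theta+\MM(a)/2\qquad\text{if }\lambda/T\le\rho\le r/4.
\]
If $\rho\ge r/4$, then $\mu_t^\lambda(I(a,\rho))\le\mu_t^\lambda(I(b,\rho+r))\le5\theta\rho$. Since $\MM(a)$ is finite, it follows that $\MM(a)\le3208\,\theta$. \qed

\subsection{Proof of Lemma \ref{mor}}
By symmetry we may assume that $\Lambda'(\xi)>\Lambda'(\eta)$. We call $t$ a \emph{good time} if the goodness conditions of the lemma hold at $t$.

{\bf Step 1.} We construct $H$. Let $b_l:=\xi+2lr$ and $(\sigma_{-1},\sigma_0,\sigma_1):=(1,-2,1)$. Given measures $\nu_l\in\PP(b_l,r)$, we put
\[
\psi(z):=\frac1{2r}\sum_{l=-1}^1\sigma_l\int(z-a)_+\,d\nu_l(a).
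\]
This function is supported in $I(\xi,3r)$, and its second derivative has total variation at most $2/r$. On $I(b_{-1},r)$ it equals $(2r)^{-1}\int(z-a)_+\,d\nu_{-1}$, and on $I(b_1,r)$ it equals $(2r)^{-1}\int(a-z)_+\,d\nu_1$. On $I(\xi,r)$ we have
\[
\psi(z)=1-\frac1{2r}\int|z-a|\,d\nu_0(a)\ge\frac12.
\]
Hence $\psi\ge\frac12\varphi_{\xi,r}^2$. Let $n,j,q$ be associated to $\psi$ as in Lemma \ref{flux}. In the same way, three measures $\nu_l'\in\PP(b_l',r')$, where $b_l':=\eta+2lr'$, define $n',j',q'$. Let
\begin{align*}
\mathcal I&:=-\frac12\iint\sgn(x-y)\,n(x)\,n'(y)\,dx\,dy,\\
\mathcal U_\pm&:=\frac\Gamma{\theta r^2}\sum_{l=-1}^1\int\big[U\pm\CC-200\,\theta(a-b_l)^2\big]\,d\nu_l(a),
\end{align*}
and define $\mathcal U'_\pm$ similarly. We maximize over all six measures:
\[
\GG_+(t):=\max\Big[\frac{\mathcal I}{\theta r\,\theta'r'}+\mathcal U_++\mathcal U_+'\Big],\qquad \GG_-(t):=\max\big[\mathcal U_-+\mathcal U_-'\big].
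\]
The maxima are attained, by weak compactness. They are continuous in $(t,\xi,\eta)$ and Lipschitz in $t$, since $u$ is smooth and $\CC,\CC'$ are admissible.

For every $\nu\in\PP(b_l,r)$ we have $\int\CC\,d\nu=\CC(b_l)+O(\theta r^2)$. At good times we also have $\|n\|_{L^1}\lesssim\theta r$ and $\|n'\|_{L^1}\lesssim\theta'r'$. So at good times $\GG_+-\GG_-$ equals the two sums in \eqref{H}, up to a remainder of size at most $C\Gamma$. We define $R$, for all times, by truncating this remainder to $[-2C\Gamma,2C\Gamma]$. Then $H=\GG_+-\GG_-$ in a neighborhood of every good time.

{\bf Step 2.} We show that at a good time all the maximizing measures are supported on good points. For $\GG_-$ this is Lemma \ref{select} with $f=-\CC$ or $f=-\CC'$.

For $\GG_+$ we freeze five of the measures and vary the sixth, say $\nu_l$. Let $v:=u_{\xi,8r}$. The frequency support of $k_{r/K}$ shows that $n=k_{r/K}*\Re(\overline v\,\psi(D)v)$. Therefore
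\[
\mathcal I=\sum_l\frac{\sigma_l}{2r}\int G\,d\nu_l,\qquad G(a):=\Re\int W\,\overline v\,(D-a)_+v\,dx,
\]
where $W:=-\frac12k_{r/K}*\sgn*\,n'$. This function satisfies $\|W\|_{L^\infty}+\|\partial_xW\|_{L^1}\lesssim\theta'r'$. It follows that $\nu_l$ is a maximizer of the type in Lemma \ref{select}, with
\[
f=\CC+\frac{\sigma_lG}{2\Gamma\theta'r'}.
\]
Clearly $|G|\lesssim\theta'r'\,\theta r^2$. Since $\Gamma\ge K\gg\log T$, the hypotheses of that lemma will follow once we show that
\begin{equation}\label{G}
|\Box_hG(a)|\lesssim\theta'r'h^2\MM(a)\log T\qquad\text{for }h\ge\lambda/T.
\end{equation}

We have $\Box_hG(a)=\Re\int W\,\overline v\,v_h\,dx$, where $v_h:=(h-|D-a|)_+v$. We split $v$ sharply into the part with frequencies in $I(a,2h)$ and the parts $v^\rho$ with frequencies in $I(a,2\rho)\setminus I(a,\rho)$, for $\rho=2h,4h,\dots$. Only $O(\log T)$ of these parts are nonzero. The first part contributes $O(\|W\|_{L^\infty}h^2\MM(a))$. The frequencies of $v_h$ and $v^\rho$ differ by at least $\rho/2$, so $v^\rho$ contributes at most
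\[
C\frac{\|\partial_xW\|_{L^1}}\rho\,\|\widehat{v_h}\|_{L^1}\|\widehat{v^\rho}\|_{L^1}\lesssim\frac{\theta'r'}\rho\cdot h^2\MM(a)^{1/2}\cdot\rho\,\MM(a)^{1/2}.
\]
This proves \eqref{G}.

{\bf Step 3.} We differentiate at a good time at which $\dot\GG_\pm$, $\partial_t\CC$, and $\partial_t\CC'$ exist. Let $\nu_l,\nu'_l$ be maximizers for $\GG_+$, and let $\widetilde\nu_l,\widetilde\nu'_l$ be maximizers for $\GG_-$. Put
\[
\pi:=\sum_l(\nu_l+\widetilde\nu_l),\qquad \pi':=\sum_l(\nu'_l+\widetilde\nu'_l).
\]
By \eqref{envthm} we may hold these measures fixed when computing $\dot H$.

The function $\int(\,\cdot-a)_+\,d(\nu_l-\widetilde\nu_l)(a)$ is supported in $I(b_l,r)$, because the two measures have the same mass and barycenter. By \eqref{src}, the contribution of $\mathcal U_+-\mathcal U_-$ to $\dot H$ is therefore at most
\begin{equation}\label{dU}
\frac\Gamma{\theta r^2}\int(\partial_t\CC+F_\lambda+E_\lambda)\,d\pi.
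\end{equation}
The same holds for the primed terms. Next, the balance laws give
\[
\dot{\mathcal I}\le-\int(jn'-nj')\,dx+\|q\|_{L^1}\|n'\|_{L^1}+\|q'\|_{L^1}\|n\|_{L^1}.
\]
Using \eqref{src} again,
\begin{equation}\label{dq}
\frac{\|q\|_{L^1}\|n'\|_{L^1}}{\theta r\,\theta'r'}\le\frac C{\theta r^2}\int(F_\lambda+E_\lambda)\,d\pi,
\end{equation}
and similarly for $q'$.

Finally, we write
\[
jn'-nj'=(j-V_-n)\,n'+(V_--V'_+)\,nn'+n\,(V'_+n'-j').
\]
The function $\Lambda'$ is monotone on each half-line and has opposite signs on the two half-lines. The definition of $r$ and $r'$ therefore gives
\[
V_--V_+'\approx\Delta,\qquad (V_+-V_-)+(V'_+-V'_-)\lesssim\Delta.
\]
Lemma \ref{flux} (iii) applies, since $\mu_t(I(\xi,8r))\le8\theta r\le8K^{-1}r\lambda^{\alpha-2}$, and likewise at $\eta$. It shows that
\[
jn'-nj'\ge c\Delta\,n_{\xi,r}\,n_{\eta,r'}-CK^{-3/4}\Delta\,n_{\xi,8r}\,n_{\eta,8r'}.
\]
Together with \eqref{dU} and \eqref{dq}, this gives \eqref{dH}. \qed

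\section{Proof of Lemma \ref{flux}}\label{s6}

Let $\psi$ be as in part (ii). We write
\[
\nu:=\psi'',\qquad w:=k_{r/K},\qquad v:=u_{b,8r}.
\]
As above, $n=w*\Re(\overline v\,\psi(D)v)$ and $\widetilde n\approx w*|v|^2$. Since $\int n\,dx=\int\psi\,d\mu_t$, the first inequality in \eqref{src} follows from the balance law.

We will use the following bound repeatedly. If $p$ is supported in an interval of length $O(\rho)$ and $p''$ is a finite measure, then the kernel $\check p$ of $p(D)$ satisfies
\begin{equation}\label{pk}
|\check p(x)|\lesssim\|p''\|\min(\rho^2,x^{-2})\lesssim\rho\,\|p''\|\,k_\rho(x).
\end{equation}

{\bf Step 1.} We compute $\partial_tn$. The linear part of the equation contributes $-\partial_xj_1$. Here $j_1$ is $w$ convolved with the real part of the bilinear form in $(v,\overline v)$ with symbol
\[
\psi(\xi_1)\frac{\Lambda(\xi_1)-\Lambda(\xi_2)}{\xi_1-\xi_2}=\psi(\xi_1)\Lambda'(\xi_1)+(\xi_1-\xi_2)\psi(\xi_1)m(\xi_1,\xi_2).
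\]
On $I(b,9r)^2$ the function $m$ has size $\lambda^{\alpha-2}$ and is smooth at scale $\lambda$. The factor $\xi_1-\xi_2$ puts a derivative on $w$, and $|\partial_xw|\lesssim(r/K)w$. So if $\|\nu\|\lesssim1/r$, then
\begin{equation}\label{j1}
j_1=w*\Re\big(\overline v\,(\psi\Lambda')(D)v\big)+O\big(K^{-1}r\lambda^{\alpha-2}\,\widetilde n\big).
\end{equation}

For the nonlinear part, let $\zeta:=\xi_1-\xi_2+\xi_3-\xi_4$ and
\[
\TT[m](x):=\frac1{(2\pi)^2}\int_{\R^4}e^{ix\zeta}\,m\,\widehat u(\xi_1)\overline{\widehat u(\xi_2)}\,\widehat u(\xi_3)\overline{\widehat u(\xi_4)}\,d\xi_1\cdots d\xi_4.
\]
The nonlinearity contributes $c_0\,w*\Im\TT[\psi(\xi_4)+\psi(\xi_4+\zeta)]$. We symmetrize under $\xi_1\leftrightarrow\xi_3$, under $\xi_2\leftrightarrow\xi_4$, and under complex conjugation. This contribution becomes
\[
\frac{c_0}{4\sqrt{-1}}\,w*\TT[S_\psi],\qquad S_\psi:=\sum_{i=1}^4(-1)^i\big[\psi(\xi_i)+\psi(\xi_i+(-1)^i\zeta)\big].
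\]
The conservation of mass and momentum enters through the identity
\begin{equation}\label{aff}
S_L=2L'\zeta\qquad\text{if }L\text{ is affine}.
\end{equation}
Terms whose symbol has a factor $\zeta$ are derivatives in $x$. We will put such terms into a current $j_2$, put the others into $q$, and set $j:=j_1+j_2$. At the end we take real parts.

{\bf Step 2.} We decompose the frequency space. Let
\[
d:=\max\big(|\xi_1-\xi_2|,|\xi_2-\xi_3|,|\xi_3-\xi_4|,|\xi_4-\xi_1|\big).
\]
The scales $\min(d,|\xi_i|)$ define a slowly varying metric on $\{d>0,\ \xi_1\xi_2\xi_3\xi_4\ne0\}$. Hence this set can be covered by boundedly overlapping boxes $Q=I_1\times\dots\times I_4$ on which
\[
\min(d,|\xi_i|)\lesssim|I_i|\le10^{-4}\min(d,|\xi_i|),
\]
with a partition of unity by bumps $\chi_Q$ adapted to them; see \cite[Section 18.4]{Ho}. The covering does not depend on $\psi$. For a given box, $d$ denotes the value at its center. Let $p_i$ be a bump adapted to $2I_i$ and equal to $1$ on $I_i$, and let
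\[
Z_i:=k_{|I_i|}*|p_i(D)u|^2.
\]

Let $m$ be a bump adapted to $Q$. Then $\TT[m]$ is an average of products of translates of the functions $p_i(D)u$ and their conjugates, against a kernel bounded by $C\prod_ik_{|I_i|}$. Suppose also that $|\check p|\le\kappa\,k_{|I_i|}$ for some $i$. Multiplying the symbol by $p(\xi_i)$ or $p(\xi_i+(-1)^i\zeta)$ amounts to a further average, against $\check p$, over translations of the $i$-th factor and of the output. Thus, if $\widetilde m$ is either of these products, then \eqref{ker} gives
\begin{equation}\label{L1}
\|\TT[\widetilde m]\|_{L^1}\lesssim\kappa\int(Z_1Z_2Z_3Z_4)^{1/2}\,dx.
\end{equation}
Assume in addition that $|I_i|\approx d$ for all $i$, and that all the $2I_i$ lie in an interval $J\subset I(b,4r)$. Then $Z_i\lesssim d\,\mu_t(J)$ and $Z_i\lesssim k_d*|v|^2$. Using the first bound for two factors and the second for the other two, we get
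\begin{equation}\label{pw}
|\TT[\widetilde m]|\lesssim\kappa\,d\,\mu_t(J)\,k_d*|v|^2.
\end{equation}
The same bound holds for $\TT[m]$ with $\kappa=1$.

We call $Q$ \emph{transversal} if $|\zeta|\le d/20$ on $Q$. In this case the identity $\xi_1-\xi_2=\xi_4-\xi_3+\zeta$ and its analogue show that the four frequencies split into two pairs, each with gap at least $d/2$ on $Q$. Let $B_Q$ be the geometric mean of the infima of $B$ over the two corresponding rectangles $I_i\times I_{i'}$. By \eqref{dom} and the Cauchy--Schwarz inequality,
\begin{equation}\label{BQ}
\int(Z_1Z_2Z_3Z_4)^{1/2}\,dx\lesssim K^2B_Q.
\end{equation}

We can now define $E_\lambda:=\e^2\lambda M_\lambda/T+E^1+E^2$, where
\begin{align*}
E^1&:=C_1K^2\int_{|g|\in(0,\lambda/T)\cup(\lambda/K,\lambda/50)}\int_{\lambda/8\le|\xi|\le8\lambda}B(\xi,\xi+g)\,\frac{d\xi\,dg}{|g|},\\
E^2&:=C_1K^2\lambda\sum_QB_Q.
\end{align*}
The last sum is over the transversal boxes with $d>\lambda/200$ for which some $I_i$ meets $\{\lambda/8\le|\xi|\le8\lambda\}$. Part (i) of the lemma follows from \eqref{avg} and the definitions of $F_\lambda$ and $E^1$.

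{\bf Step 3.} We prove (ii). Because of the convolution with $w$, only the boxes that meet $\{|\zeta|\le r/K\}$ contribute. We consider two cases.

{\bf Case 1:} $d\le r/100$. There is an interval $J=J_Q$ of length $10d$ that contains the intervals $2I_i$ and all the values of $\xi_i\pm\zeta$ on $Q$. We may assume that $J$ meets the support of $\psi$, so that $2J\subset I(b,4r)$ and $|I_i|\approx d$. By subtracting a tangent line and cutting off, we write $\psi=L+\psi_J$ on $J$, where
\[
L\text{ is affine},\qquad |L'|\le\|\nu\|,\qquad \operatorname{supp}\psi_J\subset2J,\qquad \|\psi_J''\|\lesssim|\nu|(2J).
\]
By \eqref{aff}, $\chi_QS_\psi=2L'\zeta\chi_Q+\chi_QS_{\psi_J}$. We put the first term into the current. If $Q$ is not transversal, then $|\zeta|\approx d$ on $Q$, and we put the second term into the current as well, after dividing its symbol by $\zeta$.

By \eqref{pk} and \eqref{pw}, each box contributes to the current at most $C\|\nu\|\,d\,\mu_t(J)\,w*k_d*|v|^2$. For each dyadic size of $d$ the intervals $J_Q$ have bounded overlap. Also, $\sum_dd\,k_d\lesssim rk_r$ by \eqref{ker}, where the sum is over dyadic $d\le r$. Hence
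\begin{equation}\label{j2}
|j_2|\lesssim r\|\nu\|\,\mu_t(I(b,8r))\,\widetilde n.
\end{equation}
If $Q$ is transversal, we put the second term into $q$. By \eqref{pk}, \eqref{L1}, and \eqref{BQ}, its $L^1$ norm is at most
\begin{equation}\label{q1}
CK^2\,d\,|\nu|(2J_Q)\,B_Q.
\end{equation}

{\bf Case 2:} $d>r/100$. The box is transversal because $K$ is large, and we put the whole contribution into $q$. The $i$-th term of $S_\psi$ contributes only if $I_i$ comes within $r/K$ of the support of $\psi$. In that case $|I_i|\approx\min(d,\lambda)\gtrsim r$. By \eqref{pk} with $\rho=|I_i|$, together with \eqref{L1} and \eqref{BQ}, the $L^1$ norm of the contribution is at most
\begin{equation}\label{q2}
CK^2\min(d,\lambda)\,\|\nu\|\,B_Q.
\end{equation}

It remains to sum \eqref{q1} and \eqref{q2}. The boxes with $d>\lambda/200$ give at most $CC_1^{-1}\|\nu\|E^2$. If $d\le\lambda/200$, then
\[
d\,B_Q\lesssim\iint B(\xi,\eta)\,\frac{d\xi\,d\eta}{|\xi-\eta|},
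\]
where the integral is over the two rectangles that define $B_Q$. On these rectangles $\lambda/8\le|\xi|\le8\lambda$ and $|\xi-\eta|\le\lambda/50$. Moreover $|a-\xi|\le10^4|\xi-\eta|$, for every $a\in2J_Q$ in Case 1 and for every $a$ in the support of $\nu$ in Case 2. For each $a$ and each dyadic size of $d$ there are $O(1)$ such boxes. Their total contribution is therefore at most
\[
CC_1^{-1}\int\big(F_\lambda(a)+E^1\big)\,d|\nu|(a).
\]
This proves \eqref{src} if $C_1$ is large enough.

{\bf Step 4.} We prove \eqref{E}. Recall that $\omega(\lambda)M_\lambda\lesssim\e^2$. By \eqref{bern},
\[
\int_{\lambda/8\le|\xi|\le8\lambda}B(\xi,\xi+g)\,d\xi\lesssim g^2M_\lambda^2.
\]
So the range $|g|<\lambda/T$ contributes at most $CK^2T^{-1}\lambda^2M_\lambda^2$ to $\int E^1dt$. By the definition of $X_*$, the range $|g|>\lambda/K$ contributes at most $CK^2(\log K)\lambda X_*\omega(\lambda)M_\lambda^2$. Both bounds are acceptable.

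Consider now a box in the sum $E^2$, and let $\lambda_1\gtrsim\lambda$ be the dyadic size of $d$. All four frequencies are $O(\lambda_1)$, so each of the two pairs has a member of size $\approx\lambda_1$. Let $\lambda_2,\lambda_3\lesssim\lambda_1$ be the dyadic sizes of the other two members. There are $O(1)$ boxes for each triple $(\lambda_1,\lambda_2,\lambda_3)$, and
\[
\int_0^{T_1}B_Q\,dt\lesssim X_*M_{\lambda_1}\big(\omega(\lambda_2)M_{\lambda_2}\big)^{1/2}\big(\omega(\lambda_3)M_{\lambda_3}\big)^{1/2}.
\]
By \eqref{env}, the terms with $\lambda_1\approx\lambda$ add up to $O(X_*\e^2M_\lambda)$. If $\lambda_1\gg\lambda$, then one of $\lambda_2,\lambda_3$ is comparable to $\lambda$. By monotonicity,
\[
M_{\lambda_1}\big(\omega(\lambda)M_\lambda\big)^{1/2}\le M_\lambda\big(\omega(\lambda_1)M_{\lambda_1}\big)^{1/2},
\]
so these terms also add up to $O(X_*\e^2M_\lambda)$. This proves \eqref{E}.

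{\bf Step 5.} We prove (iii). Fix $z\in\R$ and let $\varpi(x):=w(z-x)^{1/2}$. The properties of $k$ give
\[
\Big|\frac{\varpi(x+h)}{\varpi(x)}-1\Big|\lesssim\Big(\frac{r|h|}K\Big)^{3/4}\qquad\text{for all }x,h.
\]
Let $p$ be real and supported in $I(b,3r)$, with $\|p''\|\lesssim1/r$. By the first inequality in \eqref{pk}, $|\check p(h)|\lesssim r\langle rh\rangle^{-2}$. Minkowski's inequality then gives
\[
\|[\varpi,p(D)]v\|_{L^2}\lesssim K^{-3/4}\|\varpi v\|_{L^2}.
\]
Since $\|\varpi v\|_{L^2}^2\approx\widetilde n(z)$, we conclude that
\begin{equation}\label{gard}
\big[w*\Re(\overline v\,p(D)v)\big](z)=\langle p(D)\varpi v,\varpi v\rangle+O\big(K^{-3/4}\widetilde n(z)\big).
\end{equation}
For $p=\varphi_{b,r}$ the same commutator bound gives
\[
\|\varphi_{b,r}(D)\varpi v\|_{L^2}^2=n_{b,r}(z)+O\big(K^{-3/4}\widetilde n(z)\big).
\]
Since $\psi-\frac12\varphi_{b,r}^2$ is nonnegative and bounded, \eqref{gard} with $p=\psi$ proves the claim about $n-\frac12n_{b,r}$.

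For the other two functions, note that $V_+-V_-\approx r\lambda^{\alpha-2}$. By \eqref{j1}, \eqref{j2}, and the assumption on $\mu_t(I(b,8r))$,
\[
j=w*\Re\big(\overline v\,(\psi\Lambda')(D)v\big)+O\big(K^{-1}(V_+-V_-)\widetilde n\big).
\]
The claims follow by applying \eqref{gard} to the bounded nonnegative symbols
\[
\frac{\psi\,(\Lambda'-V_-)}{V_+-V_-}\qquad\text{and}\qquad\frac{\psi\,(V_+-\Lambda')}{V_+-V_-}.
\]
This completes the proof of the lemma. \qed

\end{document}
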